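\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}

\title[The affine quadric and homogeneous hypersurfaces]
{A global embedding of the affine quadric threefold and compact homogeneous hypersurfaces in $\mathbb C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32C09, 32V40, 32M17, 32E20}
\keywords{Homogeneous hypersurfaces, CR embeddings, Fatou--Bieberbach domains}

\begin{document}

\begin{abstract}
We prove that the affine quadric $Q^3\cong SL_2(\mathbb C)$ is biholomorphic to a domain in $\mathbb C^3$. This strengthens Fang's embedding theorem for its compact subsets: one entire map embeds all the Morimoto--Nagano models $M_t^3$. We also classify the compact homogeneous real-analytic hypersurfaces in $\mathbb C^n$, $n\geq2$, without assuming simple connectivity. They are the spheres and the three families $M_t^3$, $M_t^3/{\pm}$ and $M_t^7/{\pm}$, and every $t>1$ occurs in each family.
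\end{abstract}

\maketitle

\section{Introduction}

This paper treats two embedding problems attached to compact homogeneous hypersurfaces in $\CC^n$, $n\geq2$. We call a hypersurface \emph{homogeneous} if some connected Lie group of CR automorphisms is transitive on it. The nonspherical models lie in the quadric
\[
Q^n=\{z\in\CC^{n+1}:z_1^2+\dots+z_{n+1}^2=1\}.
\]
For $t>1$, put $D_t^n=\{z\in Q^n:|z|^2<t\}$ and $M_t^n=\partial D_t^n$. The symbol $/{\pm}$ denotes the quotient by the free involution $z\mapsto-z$.

Morimoto and Nagano~\cite{MN} showed that a compact, simply connected, homogeneous real-analytic hypersurface in $\CC^n$ is CR-equivalent to the sphere or to some $M_t^n$ with $n=3,7$. Isaev~\cite{I1} excluded $M_t^7$, using the nonexistence of totally real embeddings $S^7\to\CC^7$ \cite{Gr,SZ}. Starting from a map of Ahern and Rudin~\cite{AR}, he embedded $M_t^3$ for $t$ near $1$, and later for $t<\sqrt5/2$ \cite{I2}. Fang~\cite{Fang} removed the bound on $t$, and so settled the simply connected case.

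\begin{theorem}[Fang, 2026]
Each $\overline{D_t^3}$ has a neighborhood in $Q^3$ that embeds holomorphically in $\CC^3$.
\end{theorem}

Fang's map depends on $t$, and its general fiber in $Q^3$ is infinite. Moreover, $H_3(D_t^3)\neq0$, so no embedded copy of $D_t^3$ is Runge in $\CC^3$, and the usual Anders\'en--Lempert passage to the limit does not apply. Our main theorem embeds the whole quadric.

\begin{theorem}\label{thm:main}
There is an entire map $\Phi:\CC^4\to\CC^3$ that maps $Q^3$ biholomorphically onto a domain in $\CC^3$. In particular, $\Phi$ embeds all the $M_t^3$, $t>1$, with pairwise disjoint images.
\end{theorem}

The second problem is to drop simple connectivity. The new candidates are the quotients $M_t^n/{\pm}$. Totally real embeddings of $\mathbb{RP}^n$, whose existence is a topological question \cite{Gr,Au}, realize them only for $t$ close to $1$. We obtain the full range.

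\begin{theorem}\label{thm:quot}
Let $n=3$ or $7$. Each $\overline{D_t^n}/{\pm}$ has a neighborhood in $Q^n/{\pm}$ that embeds holomorphically in $\CC^n$.
\end{theorem}

Thus $M_t^7/{\pm}$ embeds in $\CC^7$, although its double cover does not. We make no claim about embedding all of $Q^n/{\pm}$. Theorem~\ref{thm:quot} is enough to complete the classification.

\begin{theorem}\label{thm:class}
Up to CR equivalence, the compact homogeneous real-analytic hypersurfaces in $\CC^n$, $n\geq2$, are exactly the following:
\begin{enumerate}
\item the sphere $S^{2n-1}$;
\item for $n=3$, the manifolds $M_t^3$ and $M_t^3/{\pm}$, $t>1$;
\item for $n=7$, the manifolds $M_t^7/{\pm}$, $t>1$.
\end{enumerate}
No two of them are equivalent.
\end{theorem}

Here are the ideas of the proofs. For Theorem~\ref{thm:main}, we intersect $Q^3$ with an attracting basin of an explicit polynomial automorphism of $\CC^4$. The result is a copy of $Q^3$ with only one limit point at infinity, as happens for H\'enon basins in the plane. Fang's map is injective on such a copy. For Theorem~\ref{thm:quot}, we work near the cone of squares of polynomials, the complex form of Hopf's embedding of projective space~\cite{Hopf}. In dimension three this gives a formula. In dimension seven it gives a smooth embedding that is holomorphic away from a neighborhood of a hypersurface. We repair it there by contracting a loop of embeddings of that hypersurface. The main tool is that, in positive codimension, a small perturbation makes an embedded Stein compact polynomially convex.

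\section{The embedding of the whole quadric}

In the coordinates
\[
a=z_3+iz_4,\quad b=z_1+iz_2,\quad c=-z_1+iz_2,\quad d=z_3-iz_4,
\]
we have $Q^3=\{W=(a,b,c,d):\det W:=ad-bc=1\}=SL_2(\CC)$. Let $\|W\|$ be the maximum norm. Up to the order of its components, Fang's map \cite{Fang} is
\[
F_\lambda(W)=\bigl(e^{\lambda s}a,\ e^{\lambda s}b,\ e^{-2\lambda s}cd\,h(s)\bigr),
\qquad s=ad,\quad h(s)=\frac{e^{2\pi is}-1}{s(s-1)},\quad\lambda>0.
\]
It builds on a method of Bell and Narasimhan and an ansatz of Isaev. The function $h$ is entire, and $h(0)h(1)\neq0$. We first find unbounded sets on which $F_\lambda$ is injective.

\begin{lemma}\label{lem:inj}
Let $C\geq1$ and $e^{2\lambda}>2C^2$. Then $F_\lambda$ is injective on the set of $W\in Q^3$ with
\begin{equation}\label{eq:comp}
C^{-1}(1+|s|)\leq|a|^2+|b|^2\leq C(1+|s|).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $W,W'$ lie in this set and $F_\lambda(W)=F_\lambda(W')$. On $Q^3$ the three components of $F_\lambda$ have product $e^{2\pi is}-1$. Hence $s'=s+m$ with $m\in\ZZ$, and $(a,b)=e^{\lambda m}(a',b')$. By symmetry, let $m\geq0$. Then
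\[
e^{2\lambda m}=\frac{|a|^2+|b|^2}{|a'|^2+|b'|^2}\leq C^2\,\frac{1+|s|}{1+|s'|}\leq C^2(1+m),
\]
which forces $m=0$. So $a'=a$, $b'=b$, $ad'=ad$ and $bc'=bc$. If $ab\neq0$, then $W'=W$. If $a=0$, then $s=0$ and $c'=c\neq0$, and the third component gives $d'=d$. If $b=0$, then $s=1$ and $d'=d\neq0$, and it gives $c'=c$.
\end{proof}

The main theorem is now reduced to placing a copy of $Q^3$ in such a set.

\begin{proposition}\label{prop:cone}
There is an injective entire map $\Theta:\CC^4\to\CC^4$ with $\det\circ\,\Theta=\det$ such that $[W]\to[1:1:1:1]$ in $\mathbb{CP}^3$ as $\|W\|\to\infty$ with $W\in\Theta(Q^3)$.
\end{proposition}

Consider the polynomial map
\[
g(a,b,c,d)=\tfrac12\bigl(d+ab,\ \ c+a^2+b^2(d+ab),\ \ b,\ \ a+b^3\bigr).
\]
It is the composition of the shears $W\mapsto(a,b,c+a^2,d+ab)$ and $W\mapsto(a+b^3,b,c+b^2d,d)$, followed by $\Lambda(W)=\frac12(d,c,b,a)$. Hence $g$ is an automorphism of $\CC^4$, with $g(0)=0$, $g'(0)=\Lambda$ and $\det\circ\, g=\frac14\det$.

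\begin{lemma}\label{lem:escape}
For each $\varepsilon\in(0,1)$ there is $R_0>0$ such that the set
\[
E_\varepsilon=\{W:|\det W|\leq1,\ \|W\|\geq R_0,\ \max(|a|,|b|,|d|)\geq\varepsilon\|W\|\}
\]
is mapped into itself by $g^2=g\circ g$, and $\|g^2(W)\|\geq2\|W\|$ on it.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:escape}]
Call a sequence of points $W$ \emph{admissible} if $|\det W|\leq1$, $R:=\|W\|\to\infty$, and $\max(|a|,|b|,|d|)/R$ is eventually bounded away from zero. We omit the index.

Suppose that an admissible sequence satisfies $\|g(W)\|=O(R)$. The last component of $g$ gives $b=O(R^{1/3})$. The first two then give $a^2=O(R^{5/3})$. Thus $a,b=o(R)$, and $|d|/R$ is bounded away from zero. From $ad=bc+O(1)$ we get $a=O(1+|b|)$, so $a^2$ and $ab$ are $o(R)$. Therefore $|d+ab|$ is comparable to $R$, while the second component gives $b^2(d+ab)=O(R)$. It follows that $b$, and hence $a$, is bounded.

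So every admissible sequence has a subsequence of one of two types:
\begin{enumerate}
\item[(i)] $\|g(W)\|/R\to\infty$;
\item[(ii)] $a$ and $b$ are bounded, and $|d|$ is comparable to $R$.
\end{enumerate}
For either type, $\|g(W)\|/R$ is bounded away from zero and the third component of $g(W)$ is $o(\|g(W)\|)$. In particular, $g(W)$ is again admissible. For type (ii), the first component of $g(W)$ tends to infinity, so no subsequence of $g(W)$ has type (ii). Consequently, along every admissible sequence, $\|g^2(W)\|/R\to\infty$ and the third component of $g^2(W)$ is $o(\|g^2(W)\|)$. If the lemma failed for arbitrarily large $R_0$, the offending points would form an admissible sequence contradicting this.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
Let $\Omega=\{W:g^k(W)\to0\}$. All eigenvalues of $\Lambda$ have modulus $1/2$. By Rosay and Rudin \cite[Theorem 9.1]{RR}, the limit $\Psi=\lim_k\Lambda^{-k}g^k$ exists and maps $\Omega$ biholomorphically onto $\CC^4$. Each $\Lambda^{-k}g^k$ preserves $\det$, so $\Psi^{-1}(Q^3)=\Omega\cap Q^3$. By Lemma~\ref{lem:escape}, $\Omega$ misses every $E_\varepsilon$. Hence $[W]\to[0:0:1:0]$ as $W\to\infty$ in $\Omega\cap Q^3$. Finally, choose $U,V\in SL_2(\CC)$ with
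$U\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)V=\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$,
and put $\Theta(W)=U\,\Psi^{-1}(W)\,V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $(|a|^2+|b|^2)/(1+|ad|)$ is positive and continuous on $Q^3$, and it tends to $2$ at infinity in $\Theta(Q^3)$. So \eqref{eq:comp} holds on $\Theta(Q^3)$ for some $C$. For large $\lambda$, the entire map $\Phi=F_\lambda\circ\Theta$ is therefore injective on $Q^3$. An injective holomorphic map between manifolds of equal dimension is biholomorphic onto an open set.
\end{proof}

\section{The quotient in dimension three}\label{sec:three}

Let $n=2k-1$. Regard $x\in\CC^k$ as the polynomial $\sum_{j<k}x_j\tau^j$, and $\CC^n$ as the space of polynomials of degree less than $n$. The map $x\mapsto x^2$ determines $x$ up to sign, and its differential $u\mapsto2xu$ is injective for $x\neq0$. It identifies
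\[
\Sigma=(\CC^k\setminus\{0\})/{\pm}
\]
with a closed submanifold of $\CC^n\setminus\{0\}$. Let $N$ be the normal bundle of $\Sigma$.

\begin{lemma}\label{lem:tube}
Let $\pi:Y\to\Sigma$ and $V:Y\to\CC^n$ be smooth maps such that the induced map $(\pi,[V]):Y\to N$ is an injective immersion. If $L\subset Y$ is compact, then $\pi+\delta V$ embeds a neighborhood of $L$ for all small $\delta>0$.
\end{lemma}

\begin{proof}
Use a smooth tubular neighborhood to view $\pi+\delta V$ as a map into $N$, and multiply its fiber component by $1/\delta$. As $\delta\to0$, the resulting maps converge to $(\pi,[V])$ in $C^1$ near $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quot} for $n=3$]
By Lemma~\ref{lem:inj}, we can fix $\lambda$ such that $F_\lambda$ is injective on $D^3_{t+1}$. Let $\zeta$ be its third component, and put
\[
x=e^{\lambda s}(a+b\tau),\qquad x'=e^{-\lambda s}(c+d\tau),\qquad \pi=x^2,\qquad V=\zeta x'^2 .
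\]
The maps $\pi$ and $V$ are holomorphic and even in $W$. The relation $\det(x,x')=1$ determines $x'$ modulo $x$. So the class of $x'^2$ in $N$ depends only on $x^2$, and it trivializes $N$. In this trivialization $(\pi,[V])=(\pm x,\zeta)$. This is injective on $D^3_{t+1}/{\pm}$, because $F_\lambda(\pm W)=(\pm x,\zeta)$, and so it is also an immersion. By Lemma~\ref{lem:tube}, $x^2+\delta\zeta x'^2$ is the required embedding for small $\delta$.
\end{proof}

\section{Loops of embedded complex hypersurfaces}

This section prepares the case $n=7$. Let
\[
Z=(Q^3/{\pm})\times Q^2,\qquad \rho(z,z')=|z|^2+|z'|^2 .
\]
Then $Z$ is a Stein fivefold with a holomorphic volume form, and $\rho$ is a strictly plurisubharmonic exhaustion. Its critical set is its minimum set $Z_\RR=\mathbb{RP}^3\times S^2$.

A \emph{family of embeddings near} a compact set $A\subset Z$ is a continuous family of injective holomorphic immersions of a fixed neighborhood of $A$ into $\CC^6$. A loop is \emph{contractible near $A$} if it extends to such a family parametrized by the closed unit disc $P\subset\RR^2$.

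\begin{proposition}\label{prop:loop}
Let $K=\{\rho\leq c\}$, $c>2$. If a loop of embeddings near $K$ is contractible near $Z_\RR$, then it is contractible near $K$.
\end{proposition}

We say \emph{$\OO$-convex} for holomorphically convex in the ambient Stein manifold. We use three standard tools.

\smallskip
\noindent\textbf{(T1)} Let $G$ be a biholomorphism between open subsets of Stein manifolds, and let $A$ be an $\OO$-convex compact set in its domain. If the hull of $G(A)$ lies in the range of $G$, then $G(A)$ is $\OO$-convex. To see this, apply the Oka--Weil theorem to $u\circ G^{-1}$ for globally holomorphic $u$. Since hulls are upper semicontinuous, this gives stability: if $G(A)$ is $\OO$-convex, so is $G'(A')$ whenever $G'$ is close to $G$ on a fixed neighborhood of $A$, and $A'$ is an $\OO$-convex compact set in a small enough neighborhood of $A$. This is uniform in compact families.

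\smallskip
\noindent\textbf{(T2)} (Anders\'en--Lempert theorem with parameters \cite{Ku}, \cite[\S4.12]{Fbook}.) Let $\mathcal K\subset\RR^k\times\CC^m$, $m\geq2$, be compact, with fibers $K_q$. Let $\Phi_q^s$, $0\leq s\leq1$, be a continuous family of biholomorphic maps near $K_q$, with $\Phi^0_q=\id$ and all $\Phi_q^s(K_q)$ polynomially convex. Then $\Phi^1$ is a uniform limit on $\mathcal K$ of automorphisms of $\CC^k\times\CC^m$ that preserve $q$. If $\Phi^1$ is holomorphic near $\mathcal K$ in $\CC^{k+m}$, the convergence can be achieved on a fixed neighborhood of $\mathcal K$.

The cited theorem concerns smooth isotopies that are holomorphic in $q$. To reduce to it, approximate the isotopy by a polynomial one, using the Oka--Weil and Weierstrass theorems, and correct the endpoints linearly in $s$. Then apply (T1), noting that a compact set lying over $\RR^k$ is $\OO$-convex when its fibers are.

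\smallskip
\noindent\textbf{(T3)} (Forstneri\v c's splitting theorem \cite[Theorem 4.1]{Facta}.) Let $A,B$ be compact sets such that $A\cup B$ has a Stein neighborhood basis and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let $\gamma$ be holomorphic and close enough to the identity on a fixed neighborhood of $A\cap B$. Then $\gamma\circ\varphi=\psi$ near $A\cap B$, where $\varphi$ and $\psi$ are biholomorphic on fixed neighborhoods of $A$ and $B$, and tend to the identity with $\gamma$. If $\gamma$ preserves a holomorphic submersion, then $\varphi$ and $\psi$ can be chosen to preserve it.

\smallskip
Let $f_p$ be a family of embeddings near an $\OO$-convex set. By Cartan's Theorem B and a partition of unity in $p$, there are holomorphic maps $\nu_p$ into $\CC^6$ with $\det(df_p,\nu_p)=1$. We call $F_p(x,w)=f_p(x)+w\nu_p(x)$ a \emph{thickening} of $f_p$. It is biholomorphic near that set in $Z\times\CC$, where $Z=Z\times\{0\}$.

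The next lemma uses proper maps that omit a small ball, an idea found in Forstneri\v c and Ritter~\cite{FR}.

\begin{lemma}\label{lem:convex}
Let $f_p$ be a compact family of embeddings near an $\OO$-convex set $A\subset Z$. On a fixed neighborhood of $A$, it is a uniform limit of families $g_p$ for which every $g_p(A)$ is polynomially convex.
\end{lemma}

\begin{proof}
Let $F_p$ be a thickening. Choose an open neighborhood $\mathcal T$ of $\{(p,y):y\in f_p(A)\}$ on which $F_p^{-1}(y)$ is defined, and an open ball $\mathbb B$ containing all $f_p(A)$. If $g$ is close to $f$ on any fixed neighborhood of $A$, then $F_p^{-1}(g_p(A))$ is $\OO$-convex by the stability in (T1). By the first part of (T1), it suffices to find such a $g$ for which the hulls of the sets $g_p(A)$ lie in $\mathcal T$.

Let $(p_0,y_0)\notin\mathcal T$, with $y_0\in\overline{\mathbb B}$. On a Stein neighborhood of $A$ there is a holomorphic map $\omega$ into $(\CC^6)^*$ with $\omega(f_{p_0}-y_0)=1$. After shrinking that neighborhood, $\omega(f_p-y)$ has no zeros on it for $(p,y)$ in a compact neighborhood $\mathcal W$ of $(p_0,y_0)$. The bundle $\ker\omega$ is stably trivial of rank $5$ over a Stein fivefold. So it is trivial, and by Grauert's theorem it has a holomorphic frame $e_1,\dots,e_5$.

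Cover all the points $(p_0,y_0)$ by finitely many such sets $\mathcal W_1,\dots,\mathcal W_r$. Choose $\OO$-convex compact neighborhoods $A^0\Supset A^1\Supset\dots\Supset A^r$ of $A$ on which all these data are defined.

We make $r$ perturbations. At step $j$ we have a family $g$ as close as we like to $f$ on $A^{j-1}$, and we use the data $\omega,e_i$ of $\mathcal W_j$. Bishop's theorem on special analytic polyhedra~\cite{Bi} gives an open set $\Pi$ with $A^j\subset\Pi\Subset A^{j-1}$, and five holomorphic functions $h_i$ such that $\max|h_i|<1$ on $A^j$ and $\max|h_i|>1$ on $\partial\Pi$. Put
\[
g_p'=g_p+\sum_{i=1}^5h_i^me_i .
\]
For large $m$, $g'$ is arbitrarily close to $g$ on $A^j$, and $g_p'(\partial\Pi)$ misses $\overline{\mathbb B}$. By Remmert's theorem, $g'_p(\Pi)\cap\mathbb B$ is a closed analytic subset of $\mathbb B$. It therefore contains the hull of $g_p'(A)$. For $(p,y)\in\mathcal W_j$, the function $\omega(g'_p-y)=\omega(g_p-y)$ has no zeros on $\Pi$. Hence the hulls miss $\mathcal W_j$. This persists under the later perturbations if they are small enough.
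\end{proof}

We next enlarge the domain of a contraction by one cap. Let $U\subset Z$ be a closed coordinate ball, so small that its compact convex subsets are $\OO$-convex. Let $z_1,\dots,z_5$ be affine coordinates on $U$. Let $A'\subset Z$ be an $\OO$-convex compact set, and suppose that
\[
B=\{z\in A'\cap U:\re z_1\geq-1\}
\]
is convex, lies in the interior of $U$, and contains a point $z^0$ with $\re z_1^0\leq0$. For $l\geq0$, put
\[
A(l)=A'\setminus\{z\in B:\re z_1>l\}.
\]
These sets are $\OO$-convex, by Rossi's local maximum principle applied to $\re z_1$.

\begin{lemma}\label{lem:cap}
A loop of embeddings near $A'$ that is contractible near $A(0)$ is contractible near $A'$.
\end{lemma}

\begin{proof}
Small perturbations of the loop on a fixed neighborhood of $A'$ are harmless, since a linear homotopy undoes them.

\emph{Step 1: preparation.} Let $f_p$, $p\in P$, be a contraction near $A(0)$, with $f_p=f_{p/|p|}$ for $|p|\geq1/4$. Apply Lemma~\ref{lem:convex} first to $A'$ and then to $A(0)$, cutting off the perturbations in $p$ and using (T1). In this way we make $f_p(A(0))$ polynomially convex for all $p$, while for $|p|\geq3/4$ the map $f_p$ is an embedding near $A'$ with $f_p(A')$ polynomially convex.

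Let $l(p)=C(p_1^2+p_2^2)^k$, where $C>1+\max_B|z_1|$, and set
\[
\mathcal A=\{(p,x):p\in P,\ x\in A(l(p))\},\qquad\mathcal B=P\times B,\qquad\mathcal C=\mathcal A\cap\mathcal B .
\]
For large $k$, each $f_p$ is an embedding near $A(l(p))$, with polynomially convex image of that set. After approximation, $f$ is holomorphic in $(p,x)$. Thickening gives a $p$-preserving biholomorphism $F$ from a neighborhood of $\mathcal A$ in $\CC^2\times Z\times\CC$ into $\CC^2\times\CC^6$, with $F(\mathcal A)$ polynomially convex. We call the thickening coordinate $z_6$, and regard $U\times\CC$ as a subset of $\CC^6$.

\emph{Step 2: gluing.} The maps $F_p(z^0)+s^{-1}\bigl(F_p(z^0+s(z-z^0))-F_p(z^0)\bigr)$ join $F_p$ to its affine part near the convex fiber of $\mathcal C$. By (T1), they send that fiber to polynomially convex sets. Since $P$ is contractible, the affine parts can be joined continuously to the identity. So (T2) gives $p$-preserving automorphisms $\alpha$ with $\gamma=\alpha\circ F$ arbitrarily close to the identity on a fixed neighborhood of $\mathcal C$. By (T3), the formulas
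\[
G=\alpha\circ F\circ\varphi\ \text{ near }\mathcal A,\qquad G=\psi\ \text{ near }\mathcal B
\]
define a $p$-preserving holomorphic map near $P\times A'$. It is injective on a fixed neighborhood $\mathcal V$ of $\mathcal A$, and also near $\mathcal B$. It remains to remove the double points between $\mathcal B$ and $\mathcal R=P\times\overline{A'\setminus B}$.

\emph{Step 3: separation over the line $\re z_1=l(p)$.} Before fixing $\alpha$, choose a small $\OO$-convex compact neighborhood $\mathcal N$ of $\mathcal A$ with $F(\mathcal N)$ polynomially convex. Let $\mathcal N'$ be the part of $\mathcal N$ over $U$ where $\re z_1\geq-1/2$, and let $\mathcal N''=\overline{\mathcal N\setminus\mathcal N'}$. For small $\mathcal N$, the set $\mathcal N'$ lies where $\gamma$ approximates the identity, and $\re z_1=-1/2$ on $\mathcal N'\cap\mathcal N''$. Let $B^\kappa$ be the closed $\kappa$-neighborhood of $B$ in $\CC^6$. Fix $\kappa\in(0,1/4)$ such that
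\[
\mathcal S=\{(p,z)\in P\times B^\kappa:\re z_1=l(p)\}
\]
lies in the interior of $\mathcal N'$. Now take $\gamma$ so close to the identity that
\[
\mathcal S\subset\gamma(\mathcal N'),\qquad \re z_1<0\text{ on }\gamma(\mathcal N'\cap\mathcal N''),\qquad \varphi(\mathcal R)\subset\mathcal N'',\qquad|\psi-\id|<\kappa/2,
\]
and that the points of $\mathcal B$ with $\re(z_1\circ\psi)\leq l(p)$ lie in $\mathcal V$.

Let $\mathcal Q=\{(p,\zeta)\in P\times z_1(B^{\kappa/2}):\re\zeta=l(p)\}$. In the polynomial coordinates $(p,i(\zeta-l(p)))$, this is a compact subset of $\RR^3$. For $q=(p,\zeta)\in\mathcal Q$, let $S_q,E_q\subset\CC^5$ be the slices of $\mathcal S$ and $\alpha F(\mathcal N'')$ at $(p,z_1)=q$. The corresponding slice of $\alpha F(\mathcal N)$ is polynomially convex. It is the disjoint union of $E_q$ and a compact set containing the convex set $S_q$. Hence $S\cup E_q$ is polynomially convex for every compact convex $S\subset S_q$.

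The complement of a polynomially convex compact set in $\CC^5$ is $4$-connected \cite{Fhull}. Also, $\{(q,y):y\notin E_q\}$ is open in $\mathcal Q\times\CC^5$. Michael's selection theorem \cite[Theorem 1.2]{Mi} extends sections of such an open set from closed subsets, when the fibers are $3$-connected and the base has dimension at most $4$. Choose $c(q,0)\in S_q$ continuously, by a partition of unity, and let $c(q,1)$ be a constant point with $\re z_2$ very large. The theorem gives a continuous extension $c(q,s)\notin E_q$ to $\mathcal Q\times[0,1]$.

Keep $E_q$ fixed. Shrink $S_q$ towards $c(q,0)$ until it is very small, and then translate it along $c(q,s)$. The union stays polynomially convex during the shrinking, as noted above. It also does so during the translation. Indeed, by compactness, a ball of uniform radius about $c(q,s)$ and the set $E_q$ are mapped into disjoint discs by some polynomial, and Kallin's lemma applies. By (T2), there is an automorphism $\beta$ preserving $(p,z_1)$ such that $z_2\circ\beta$ takes disjoint sets of values on $S_q$ and $E_q$.

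Let $g=(g_1,\dots,g_6)$ be the $\CC^6$-component of $\beta\circ G$, restricted to $z_6=0$. We have shown the following:
\begin{equation}\label{eq:sep}
\begin{gathered}
\text{if }(p,x)\in\mathcal B,\ (p,x')\in\mathcal R\text{ and }\re g_1(p,x)=l(p),\\
\text{then }(g_1,g_2)(p,x)\neq(g_1,g_2)(p,x').
\end{gathered}
\end{equation}

\emph{Step 4: a shear.} The functions $v_m=e^{m(g_1-l)}$, defined near $\mathcal B$, tend to zero near $\mathcal B\cap\{\re z_1\leq-1/2\}$. Solve the additive Cousin problem on a fixed Stein neighborhood of $P\times A'$. By the open mapping theorem, we get holomorphic functions $u_m$ there such that $u_m\to0$ near $\mathcal R$ and $u_m-v_m\to0$ near $\mathcal B$. Put
\[
g^m=(g_1,g_2,g_3+u_m,g_4,g_5,g_6).
\]
Near $\mathcal R$, this is a small perturbation of $g$. Near $\mathcal B$, it is a small perturbation of $g$ followed by the shear $z_3\mapsto z_3+e^{m(z_1-l(p))}$. So for large $m$ it is a family of embeddings on each of the two pieces.

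Suppose that $g^m(p_m,x_m)=g^m(p_m,x_m')$ for infinitely many $m$, with $x_m\in B$ and $x_m'\in A'\setminus B$. Pass to a limit $(p,x,x')$. The numbers $v_m(p_m,x_m)$ are bounded, so $\re g_1(p,x)\leq l(p)$. Equality is excluded by \eqref{eq:sep}. Thus $(p,x)$ and $(p,x')$ lie in $\mathcal V$, and $g^m\to g$ near both points. It follows that $x=x'$. But then the maps $g^m(p_m,\cdot)$ are injective on a fixed neighborhood of $x$ for large $m$, a contradiction.

Hence $\alpha_p^{-1}\circ\beta_p^{-1}\circ g^m_p$, $p\in P$, is a family of embeddings near $A'$ for large $m$. For $|p|=1$ we have $\re g_1<l(p)$ on $B$. So these maps converge near $A'$ to $F_p\circ\varphi_p$, which is as close as we like to $f_p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loop}]
The loop is contractible near $A_0=\{\rho\leq c_0\}$ for some $c_0\in(2,c)$. There are no critical values in $[c_0,c]$. The method of convex bumps \cite[Chapter 5]{Fbook} therefore gives $\OO$-convex compact sets $A_0\subset A_1\subset\dots\subset A_r=K$ with the following property. Each $\overline{A_j\setminus A_{j-1}}$ lies in the interior of a small coordinate ball $U$ in which $A_{j-1}\cap U$ and $A_j\cap U$ are nonempty and convex.

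Suppose that a contraction is defined on an open set $O\supset A_{j-1}$. For each point of $A_j\setminus O$ there is a complex affine function $z_1$ on $U$ with $\re z_1>0$ at that point and $\re z_1<-1$ on $A_{j-1}\cap U$. By compactness, removing finitely many of the caps $U\cap\{\re z_1>0\}$ from $A_j$ leaves a subset of $O$. Lemma~\ref{lem:cap} puts these caps back one at a time. So the loop is contractible near $A_j$, and induction on $j$ finishes the proof.
\end{proof}

\section{The quotient in dimension seven}

We use the notation of Section~\ref{sec:three} with $k=4$. Write
\[
X=Q^7/{\pm}=\{(x,y)\in\CC^4\times\CC^4:x\cdot y=1\}/{\pm}.
\]
The map $\pi(x,y)=x^2$ makes $X$ an affine bundle over $\Sigma$, modelled on $E=\{(x,v):x\cdot v=0\}/{\pm}$. The function $\xi=x_0x_3+x_1x_2$ is half the middle coefficient of $x^2$. So we can use it as the first coordinate of $\CC^7=\CC\times\CC^6$. It has no critical points on $\Sigma$. Put $T=\ker d\xi\subset T\Sigma$. Then $N=\CC^6/T$, and $T$, $E$, $N$ all have rank $3$.

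We first compare $E$ and $N$ over $\mathbb{RP}^7=\{|x|=1\}/{\pm}$.

\begin{lemma}\label{lem:top}
Let $O\subset\mathbb{RP}^7$ be a small open ball. There is a smooth real-linear isomorphism $\theta:E\to N$ such that $\id_T\oplus\theta$ is homotopic to a complex isomorphism, through real isomorphisms that are all complex linear outside $O$.
\end{lemma}

\begin{proof}
Complex monomorphisms $T\to T\oplus N$ are sections of a bundle with fiber $U(6)/U(3)$. This fiber is $6$-connected, with $\pi_7=\ZZ$. So for a complex isomorphism $\Gamma:T\oplus E\to T\oplus N$, the restriction $\Gamma|_T$ and the inclusion of $T$ have a difference class $o(\Gamma)\in H^7(\mathbb{RP}^7;\ZZ)=\ZZ$. We construct $\Gamma$ with $o(\Gamma)=\pm20$.

Add two trivial line bundles to the source and the target. Since $U(8)/U(6)$ is $12$-connected, every isomorphism of the enlarged bundles is homotopic to some $\Gamma\oplus\id$. The class $o(\Gamma)$ can then be computed on $T\oplus\CC^2\cong T\Sigma\oplus\CC$. The enlarged target is the trivial bundle $\CC^7\oplus\CC$. The enlarged source is $T\Sigma\oplus(E\oplus\CC\bar x)=(S^7\times\CC^8)/{\pm}$. Isomorphisms between them are odd maps $S^7\to GL_8(\CC)$. Over $S^7$, the inclusions of $T\Sigma\oplus\CC$ in the source and the target are
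\[
i_1(u,\zeta)=(u,\zeta\bar x),\qquad i_2(u,\zeta)=(2xu,\zeta),\qquad (u,\zeta)\in\CC^4\oplus\CC .
\]

The class of $i_j$ in $\pi_7(U(8)/U(3))=\ZZ$ is the intersection number of its extension to $x\in\CC^4$ with the variety of noninjective $8\times5$ matrices. For $i_1$, this is the degree of $x\mapsto\bar x$, which is $1$. For $i_2$, the matrices $u\mapsto xu$ form a $4$-dimensional linear space that meets the cone of $7\times4$ matrices of rank at most $3$ only at $0$. So the class of $i_2$ is the degree of this cone, namely $\binom73=35$.

Left multiplication by unit octonions is an odd map $S^7\to SO(8)\subset U(8)$, and it generates $\pi_7(U(8))$ \cite{ABS}. Its pointwise inverse is odd and gives the opposite generator. The map $\pi_7(U(8))\to\pi_7(U(8)/U(3))$ has cokernel $\pi_6(U(3))=\ZZ/6$. So composing $i_1$ with one of these two odd maps gives the class $1-6=-5$. As $S^7\to\mathbb{RP}^7$ has degree $2$, we obtain $2o(\Gamma)=\pm(35+5)$.

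After a homotopy of $\Gamma$, the map $\Gamma|_T$ is the inclusion outside a smaller ball in $O$. On that ball the two differ by $20$ times a generator of $\pi_7(U(6)/U(3))$. Real monomorphisms have fiber $O(12)/O(6)$. Its group $\pi_7$ is killed by $4$, because of the fibration $S^6\to O(12)/O(6)\to O(12)/O(7)$, in which the fiber and the base both have $\pi_7=\ZZ/2$. Since $4$ divides $20$, $\Gamma|_T$ is homotopic to the inclusion through real monomorphisms, relative to the complement of the ball. Lift this to a homotopy of real isomorphisms. The final one is block triangular, and scaling its off-diagonal block to zero gives $\id_T\oplus\theta$.
\end{proof}

Next we describe $X$ near $\{\xi=0\}$. Identify $x$ and $y$ with $2\times2$ matrices so that $\xi=\det x$ and $x\cdot y=\operatorname{tr}(xy)$, and put $\eta=\det y$. Identify $Z$ with the set of pairs $(\pm g,e)$, where $g\in SL_2(\CC)$ and $e$ is an idempotent matrix of rank one.

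\begin{lemma}\label{lem:prod}
There is a biholomorphism, preserving $\xi$ and $\eta$, between the subsets $\{|\xi\eta|<1/4\}$ of $\CC_\xi\times Z\times\CC_\eta$ and of $X$.
\end{lemma}

\begin{proof}
Let $\mu=\frac12(1+\sqrt{1-4\xi\eta})$, so that $\mu(1-\mu)=\xi\eta$. The map is
\[
x=\bigl(e+\xi(1-e)\bigr)g,\qquad y=g^{-1}\bigl(\mu e+\mu^{-1}\eta(1-e)\bigr).
\]
Then $xy=\mu e+(1-\mu)(1-e)$. For the inverse, take $e$ to be the spectral projector of $xy$ for $\mu$, and $g=ex+\mu^{-1}(1-e)\operatorname{adj}(y)$. Where $\xi\neq0$, this equals $(e+\xi^{-1}(1-e))x$, and the two maps are clearly inverse to each other. By continuity the same holds everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quot} for $n=7$]
Let $L=\overline{D_t^7}/{\pm}$. Choose $R>\max_L|\eta|$, and $\varepsilon>0$ with $8\varepsilon R<1$. We use the coordinates of Lemma~\ref{lem:prod}. Choose $K=\{\rho\leq c\}$ so large that
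\[
L\cap\{|\xi|\leq2\varepsilon\}\subset\CC\times J,\qquad\text{where } J=K\times\{|\eta|\leq R\}.
\]
Put $L'=L\cup(\{|\xi|\leq2\varepsilon\}\times J)$, and choose $r>\max_{L'}|x|$. We work over $\{|x|<2r\}\subset\Sigma$.

\emph{Step 1: a smooth embedding.} Apply Lemma~\ref{lem:top} with $O$ centered at a zero of $\xi$, and extend $\theta$ radially. If $O$ is small, $\theta$ and the homotopy in that lemma are complex linear on the Stein manifold $\{|x|<2r,\ |\xi|>\varepsilon/4\}$. By Grauert's Oka principle, we can deform $\theta$ there through complex isomorphisms, with a cutoff, so that it is holomorphic for $|\xi|>\varepsilon/3$. Choose a smooth lift $\tilde\theta:E\to\CC^6$ of $\theta$ and a smooth section $y_0$ of $\pi$, both holomorphic for $|\xi|>\varepsilon/2$. By Lemma~\ref{lem:tube},
\[
\sigma(x,y)=x^2+\delta\,\tilde\theta\bigl(y-y_0(x)\bigr)
\]
embeds a neighborhood of $L'$ for small $\delta$. It preserves $\xi$, and it is holomorphic for $|\xi|>\varepsilon/2$. Write $\sigma_\xi$ for its restrictions to the fibers of $\xi$. For small $\delta$ they have two further properties.
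\begin{enumerate}
\item[(a)] The family $d\sigma_\xi$ is homotopic to a family of complex isomorphisms, through real isomorphisms that are complex linear for $|\xi|>\varepsilon/2$.
\item[(b)] For $|\xi|=\varepsilon$, the set $\sigma_\xi(J)$ is polynomially convex.
\end{enumerate}

For (a), use smooth complex splittings to write $d\sigma_\xi:T\oplus E\to T\oplus N$ as
\[
\begin{pmatrix}\id+O(\delta)&O(\delta)\\O(\delta)&\delta\theta\end{pmatrix}.
\]
The linear homotopy to $\id\oplus\delta\theta$ is invertible throughout, since the Schur complements are $\delta\theta+O(\delta^2)$. Now rescale and use Lemma~\ref{lem:top}.

For (b), note that the fiber of $\Sigma$ over $\xi\neq0$ is a closed submanifold of $\CC^6$. So its subset $\{|x|\leq r\}$ is polynomially convex. Changing $\delta$ only composes $\sigma_\xi$ with a dilation of the fibers of $\pi$. Hence $\sigma_\xi$ maps an open set containing $J$ biholomorphically onto a fixed tubular neighborhood of this subset. For small $\delta$, the hull of $\sigma_\xi(J)$ lies in that neighborhood. By Lemma~\ref{lem:prod}, $J$ is $\OO$-convex in the fiber of $X$, so (T1) gives (b).

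\emph{Step 2: contracting the boundary loop.} Consider the loop $f_\xi=\sigma_\xi|_{\eta=0}$, $|\xi|=\varepsilon$, of embeddings near $K$. The maps $\sigma_\xi|_{Z_\RR\times\{0\}}$, $|\xi|\leq\varepsilon$, form a disc of smooth embeddings. By (a), their differentials are homotopic to totally real monomorphisms, and the homotopy stays totally real near the boundary of the disc. These are the hypotheses of Gromov's parametric $h$-principle for totally real embeddings \cite[\S2.4.5]{Gr}, \cite[\S7.8]{CE}. It yields a disc of totally real embeddings $Z_\RR\to\CC^6$ with the same boundary loop.

By the Weierstrass theorem, we can approximate this disc in $C^1(Z_\RR)$ by holomorphic maps $Z\to\CC^6$. The approximating maps are embeddings near $Z_\RR$, and so are their linear interpolations with $f_\xi$ on the boundary. Thus the loop is contractible near $Z_\RR$. By Proposition~\ref{prop:loop}, it extends to a family $f_p$, $|p|\leq\varepsilon$, of embeddings near $K$. By (b), (T1) and Lemma~\ref{lem:convex} with a cutoff, we can make every $f_p(K)$ polynomially convex without changing the loop.

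By (a) and $H^1(K;\ZZ)=0$, the Jacobian of $\sigma_\xi$ along $\eta=0$, $|\xi|=\varepsilon$, has a continuous logarithm. So it extends to a family of nowhere vanishing holomorphic functions near $K$ for $|p|\leq\varepsilon$. The fields $\nu$ with prescribed $\det(df_p,\nu)$ form an affine space. Hence $\partial_\eta\sigma_\xi|_{\eta=0}$ extends to a family of holomorphic fields $\nu_p$ transverse to $f_p$. For $p=u\xi$ with $0\leq u\leq1$ and $|\xi|=\varepsilon$, put
\[
\tilde\sigma_p=f_p+\eta\nu_p+u(\sigma_\xi-f_\xi-\eta\nu_\xi).
\]
For small $s_0>0$, all the maps $(z,\eta)\mapsto\tilde\sigma_p(z,s_0\eta)$ are biholomorphic near $J$.

For $|\xi|=\varepsilon$, deform $\sigma_\xi$ first through $\sigma_\xi(z,s\eta)$, with $s$ going from $1$ to $s_0$. Then deform it through $\tilde\sigma_{u\xi}(z,s_0\eta)$, with $u$ going from $1$ to $0$. The final map $G_0$ does not depend on $\xi$. By (T1), all the images of $J$ are polynomially convex.

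\emph{Step 3: gluing.} Apply (T2) to this isotopy composed with $\sigma_\xi^{-1}$, with parameter $q=(\re\xi,\operatorname{Im}\xi)\in\RR^2$. Restrict the resulting automorphisms to the conic $q_1^2+q_2^2=\varepsilon^2$, which $\xi=q_1+iq_2$ identifies with $\CC^*$. Let $G=\id_\CC\times G_0$. We obtain $\xi$-preserving automorphisms $\alpha$ of $\CC^*\times\CC^6$ such that
\[
\gamma=G^{-1}\circ\alpha\circ\sigma
\]
is arbitrarily close to the identity on a fixed neighborhood of $\{|\xi|=\varepsilon\}\times J$. For $\varepsilon'$ slightly larger than $\varepsilon$, this neighborhood contains the intersection of
\[
A=L\cap\{|\xi|\geq\varepsilon\}\qquad\text{and}\qquad B=L\cap\{|\xi|\leq\varepsilon'\}.
\]
By (T3), $\gamma\circ\varphi=\psi$ with $\varphi,\psi$ preserving $\xi$. So $\alpha\circ\sigma\circ\varphi$ near $A$ and $G\circ\psi$ near $B$ define one locally biholomorphic map near $L$. It preserves $\xi$, and it is injective on $A$ and on $B$. Each fiber of $\xi$ in $L$ lies entirely in $A$ or entirely in $B$. Hence the map is injective on $L$, and so on a neighborhood of $L$.
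\end{proof}

\section{The classification}

The reduction to symmetric spaces below is known; see \cite{MN,AHR}. We recall it to make clear that simple connectivity is not used.

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The nonspherical models are homogeneous under $SO(n+1)$, and Theorems~\ref{thm:main} and~\ref{thm:quot} realize them in $\CC^n$. For $n\geq3$, the $M_t^n$ are simply connected, nonspherical and pairwise inequivalent \cite[\S2]{I1}. Comparing fundamental groups and universal covers shows that the list has no repetitions.

Conversely, let $S\subset\CC^n$ be a compact homogeneous real-analytic hypersurface, and let $\Omega$ be the bounded domain that it bounds. Then $S$ is strongly pseudoconvex at a point farthest from the origin, and hence everywhere. Its CR automorphisms extend to $\Omega$. By Fefferman's extension theorem, it suffices to identify $\Omega$ up to biholomorphism. If $\operatorname{Aut}(\Omega)$ is noncompact, then $\Omega$ is a ball by the Wong--Rosay theorem. Otherwise the identity component $G$ of $\operatorname{Aut}(\Omega)$ is compact, and its orbits near $S$ are real hypersurfaces. In particular, $G$-invariant holomorphic functions are constant.

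By Heinzner's complexification theorem~\cite{He} and the holomorphic slice theorem~\cite{Sn}, $\Omega$ is then an invariant domain in $G^\CC\times_{H^\CC}V$, where $H\subset G$ is closed and $V$ is a complex representation of $H$. By Mostow's decomposition, this space is $G$-diffeomorphic to $G\times_H(\mathfrak g/\mathfrak h\oplus V)$. The two summands carry invariant norms, and there is a hypersurface orbit, so one summand is zero.

If $G=H$, the orbits in $V$ are spheres and $\Omega$ is a ball. If $V=0$, then $H$ is transitive on the unit sphere of $\mathfrak g/\mathfrak h$. So $G/H$ is two-point homogeneous, that is, a compact symmetric space of rank one, and its dimension is $n$. The space $G^\CC/H^\CC$ is its standard complexification, since its coordinate ring is spanned by the Laplace eigenfunctions. The domain $\Omega$ has one end and is bounded in $\CC^n$. It is therefore a tube of finite radius about $G/H$. In particular, $G/H$ has a totally real embedding in $\CC^n$.

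The normal bundle of such an embedding is isomorphic to the tangent bundle. So the Euler characteristic vanishes if $G/H$ is orientable. This excludes the complex and quaternionic projective spaces and the Cayley plane. If $G/H=S^n$, then $n=3$ \cite{Gr,SZ}, and $\Omega\cong D_t^3$. If $G/H=\mathbb{RP}^n$, its complexified tangent bundle is trivial. The stable class of that bundle is $n+1$ times a generator of $\widetilde K(\mathbb{RP}^n)=\ZZ/2^{\lfloor n/2\rfloor}$ \cite{Ad}. Hence $2^{\lfloor n/2\rfloor}$ divides $n+1$. So $n=3$ or $7$, and $\Omega\cong D_t^n/{\pm}$.
\end{proof}

\end{document}
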